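\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}

\newcommand{\En}{\mathsf{E}}
\newcommand{\crs}{\mathsf{cr}}
\newcommand{\qw}{\mathsf{w}}
\newcommand{\cw}{\mathsf{cw}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rth}{\mathbb{R}^3}
\newcommand{\stw}{\mathbb{S}^2}
\newcommand{\sth}{\mathbb{S}^3}

\begin{document}

\title{M\"obius energy for alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 05C10, 53A04}
\keywords{M\"obius energy, Alternating links, Carvings, Tree-width}

\begin{abstract}
The \emph{M\"obius energy} $\En(L)$ of a link $L$ is the infimum of O'Hara's conformally invariant energy over the curves representing $L$. Freedman, He and Wang bounded it from below by a multiple of the crossing number. We determine $\En(L)$, up to universal constant factors, for every prime alternating link: it is the least sum of the squares of the cut sizes in a recursive bisection of a reduced alternating diagram. It follows that the largest energy of a knot with at most $n$ crossings has order $n\log n$. The main tool is a bounded cocycle which turns any decomposition of the link exterior into a decomposition of the diagram. It also shows that reduced alternating diagrams of prime links minimize tree-width up to a constant factor.
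\end{abstract}

\maketitle

\section{Introduction}

A \emph{link} is a finite union of disjoint smooth simple closed curves in $\rth$, taken up to ambient isotopy, and a \emph{knot} is a connected link. We regard a \emph{diagram} as a $4$-regular graph on $\stw$ whose vertices, the \emph{crossings}, carry over/under information. It is \emph{reduced} if the four regions at each crossing are distinct, and \emph{alternating} if every edge goes from an overpass to an underpass. By the theorem of Kauffman, Murasugi and Thistlethwaite, a reduced alternating diagram of $L$ realizes the \emph{crossing number} $\crs(L)$, see \cite{Lic}. A link is \emph{prime} if it is non-trivial, non-split, and every sphere crossing it twice bounds a ball in $\sth$ which meets it in an unknotted arc.

The \emph{M\"obius energy} of a smooth representative $\gamma$ of $L$, introduced by O'Hara \cite{OH}, is
\[
\En(\gamma)=\iint_{\gamma\times\gamma}\Big(\frac1{|x-y|^2}-\frac1{d(x,y)^2}\Big)\,dx\,dy,
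\]
where $d$ is the distance along $\gamma$, infinite between different components. We write $\En(L)$ for the infimum over all such $\gamma$. Freedman, He and Wang \cite{FHW} proved that $\En$ is invariant under M\"obius transformations, that prime knot types contain minimizers, and that $\En(K)\ge 2\pi\,\crs(K)+4$ for every knot $K$. Many minimizers have been computed numerically \cite{KS}, but much less is known about the reverse inequality. The energy is at most a multiple of the $4/3$ power of the ropelength \cite{RS}, which together with \cite{DEPZ} gives a bound $n^{4/3+o(1)}$ for knots with $n$ crossings. We know of no better published bound, and of no family for which $\En/\crs$ has been shown to be unbounded.

Ram\'irez Alfons\'in and Rasskin \cite{RR} studied another measure of complexity coming from M\"obius geometry. Using circle packings, they realized every non-trivial link by a necklace of at most $5\,\crs(L)$ balls of unequal sizes, and they conjectured that for alternating links the optimal number of balls can be read from the diagram. This suggests two questions about the energy. Does the freedom to use all scales make it linear in the crossing number too? Can it be read from an alternating diagram? We show that the first answer is no and that, up to constants, the second is yes.

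For a set $S$ of vertices of a graph $G$, let $\cut(S)$ be the number of edges with exactly one end in $S$. A \emph{carving} of $G$ \cite{ST} is a tree whose inner nodes have degree three and whose leaves are the vertices of $G$. Each edge of the tree splits the leaves into a set $S$ and its complement, and has \emph{width} $\cut(S)$. We define the \emph{quadratic width}
\[
\qw(G)=\min_{\text{carvings}}\ \sum_{\text{edges }e\text{ of the carving}}\operatorname{width}(e)^2 .
\]
Throughout, $a\lesssim b$ means $a\le Cb$ for a universal constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\begin{thm}\label{main}
Let $D$ be a connected reduced diagram of a non-trivial link $L$. Then $\En(L)\lesssim\qw(D)$. If moreover $L$ is prime and $D$ is alternating, then
\[
\En(L)\asymp\qw(D).
\]
\end{thm}

This gives the sharp converse of the inequality of Freedman, He and Wang.

\begin{thm}\label{nlogn}
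Every non-split link $L$ with crossing number $n\ge2$ satisfies $\En(L)\lesssim n\log n$. For every $a\ge2$ there is a prime alternating knot $K$ with crossing number $n=2a^2-1$ and $\En(K)\gtrsim n\log n$.
\end{thm}

The topological part of the proof also applies to the tree-width $\tw$, which governs the running time of many algorithms on links.

\begin{thm}\label{treewidth}
Let $D$ be a reduced alternating diagram of a prime link $L$. Let $G$ be any diagram of $L$, or the dual graph of any triangulation of the exterior of $L$. Then $\tw(D)\lesssim\tw(G)+1$.
\end{thm}

Knots and $3$-manifolds of large tree-width were found in \cite{dMPSS,LdM,HSW}, from obstructions such as bridge surfaces, representativity and Heegaard genus. Theorem \ref{treewidth} gives the right order for every prime alternating link.

Our constants are far from sharp, and the method says nothing about exact values of the energy. We expect primeness to be unnecessary.

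\begin{conj}
$\En(L)\asymp\qw(D)$ for every connected reduced alternating diagram $D$ of a non-trivial link $L$.
\end{conj}

The lower bound has two closest precedents. Pardon \cite{Par} bounded the distortion of knots by cutting space recursively into boxes, and Gromov and Guth \cite{GG} combined such decompositions with hyperbolic straightening. On the other side, Lackenby \cite{Lac}, using work of Agol \cite{Agol}, and later Champanerkar, Kofman and Purcell \cite{CKP}, bounded the volume of alternating links by cutting along checkerboard surfaces. Our cocycle is a local and combinatorial form of those volume bounds. It records \emph{which} crossings a region of space accounts for.

The paper is organized as follows. Section \ref{sec:carv} collects facts on carvings. In Section \ref{sec:cocycle} we construct the \emph{crossing cocycle}. Theorem \ref{main} is proved in Section \ref{sec:proof}, along the following lines. For the upper bound we draw $D$ in nested round disks and give the strands random heights. For the lower bound we cut space into random nested boxes, and show that the energy controls the squares of the numbers of points in which their boundaries meet the link. The cocycle converts each box into a set of crossings with a comparably small cut, and these sets are then uncrossed into a carving. Theorems \ref{nlogn} and \ref{treewidth} are deduced in Section \ref{sec:cons}.

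\section{The carvings of a diagram.}\label{sec:carv}

Since all statements are up to constants, we assume that $D$ has $n\ge3$ crossings. The \emph{carving-width} $\cw(G)$ is the minimum over all carvings of the largest width. For graphs of degree at most four, $\cw+1\asymp\tw+1$ \cite{Bie}. All chains have coefficients in $\mathbb Z/2$, and $|z|$ is the number of simplices of a chain $z$. Sets are added by symmetric difference.

\subsection{From covers to carvings}
A \emph{cover} of a graph with vertex set $V$ is a finite rooted binary tree with a set $S_v\subset V$ at each node $v$, subject to three conditions: the root carries $V$, each leaf carries at most one vertex, and $S_v\subset S_{v'}\cup S_{v''}$ when $v',v''$ are the children of $v$. The next argument is that of Robertson and Seymour \cite{GMX}.

\begin{lem}\label{uncross}
For every cover of $G$, we have $\qw(G)\le\sum_v\cut(S_v)^2$ and $\cw(G)\le\max_v\cut(S_v)$.
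\end{lem}

\begin{proof}
Consider the covers on the same tree in which no node has a larger cut than in the given one. Choose one minimizing $\sum\cut(S_v)$ and, subject to this, $\sum|S_v|$. Recall that $\cut(S)+\cut(S')$ is at least $\cut(S\cap S')+\cut(S\cup S')$, and at least $\cut(S\setminus S')+\cut(S'\setminus S)$.

Suppose that $S_{v'}\not\subset S_v$ for a child $v'$ of $v$. Replacing $S_v$ by $S_v\cup S_{v'}$ gives a cover, so $\cut(S_v\cup S_{v'})\ge\cut(S_v)$. Hence $\cut(S_v\cap S_{v'})\le\cut(S_{v'})$, and replacing $S_{v'}$ by $S_v\cap S_{v'}$ contradicts our choice. If two siblings overlap, we can remove the overlap from one of them without increasing its cut, again a contradiction. So every set is partitioned by its children. Deleting the empty nodes and suppressing the redundant ones leaves a carving.
\end{proof}

\subsection{The pieces of a prime diagram}\label{sec:pieces}
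Let $D$ be a reduced alternating diagram of a prime link. Two regions of $D$ share at most one edge, since otherwise $D$ would be a sum of two reduced alternating diagrams, both representing non-trivial links. Thus the dual graph $\Gamma$ is a simple quadrangulation of $\stw$. Its vertices are the regions, colored black and white, and its faces are the crossings. We write $\Gamma_c$ for the $4$-cycle around a crossing $c$.

A $4$-cycle which does not bound a face splits $\Gamma$ into two simple quadrangulations, in each of which it bounds a new face. We split repeatedly, until we reach subgraphs $\Gamma_i\subset\Gamma$ in which every $4$-cycle bounds a face. Their duals $D_i$ are the \emph{pieces} of $D$; the large ones are Conway's basic polyhedra. If $D_i$ has $n_i$ vertices, then $n_i\ge3$ and $\sum(n_i-2)=n-2$, so there are fewer than $n$ pieces.

The pieces are the nodes of the \emph{splitting tree}, whose edges are the cycles used. An edge $e$ at the node $i$ determines a face $c_e$ of $\Gamma_i$, and all the pieces beyond $e$ lie in the closure of this face. Joining carvings of the pieces at the leaves $c_e$ gives a carving of $D$ with the same widths. Therefore
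\begin{equation}\label{eq:glue}
\qw(D)\le\sum_i\qw(D_i),\qquad \cw(D)\le\max_i\cw(D_i).
\end{equation}

Let $B$ and $B_i$ be the triangulations of $\stw$ obtained from $\Gamma$ and $\Gamma_i$ by adding a vertex in each face, named after that face. There is a simplicial map $p_i:B\to B_i$ which fixes the vertices of $\Gamma_i$ and sends every other vertex to the face of $\Gamma_i$ containing it. Each of the $4n_i$ triangles of $B_i$ is the image of exactly one triangle of $B$.

\begin{lem}\label{fill}
Every closed walk of length at most $4$ in $B_i$ bounds a chain of at most $8$ triangles.
\end{lem}

\begin{proof}
The walk visits added vertices at most twice. Each visit can be pushed into $\Gamma_i$ across at most two triangles, without increasing the length. The resulting walk is either zero as a chain or a $4$-cycle of $\Gamma_i$. In the latter case it bounds a face, which consists of four triangles.
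\end{proof}

\subsection{From carvings to pairs of pants}

\begin{lem}\label{pants}
Let $D$ be a connected reduced diagram. There is a family of disjoint circles $C$, transverse to $D$, with $\sum_C|C\cap D|^2\lesssim\qw(D)$, which cuts $\stw$ into small disks around the crossings and pairs of pants meeting $D$ in disjoint essential arcs.
\end{lem}

\begin{proof}
Root an optimal carving at the middle of an edge, and let $S_v$ be the set of leaves below $v$. Take nested regular neighborhoods of the subgraphs induced by the $S_v$, disjoint for disjoint sets, and keep those boundary circles which meet $D$. They cut $\stw$ into small disks around the crossings and planar surfaces $R$ which meet $D$ in disjoint arcs. Put $k_R=|\partial R\cap D|$. For the surfaces lying between a node $v$ and its children, the $k_R$ add up to $\cut(S_v)+\cut(S_{v'})+\cut(S_{v''})$. Hence $\sum_R k_R^2\lesssim\qw(D)$.

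Fix $R$ and collapse each complementary disk to a point. This gives a connected plane multigraph with $k_R/2$ edges. By following the boundary of a neighborhood of a spanning tree, we find a simple arc which passes through every vertex and crosses each edge at most twice. Regard these intersections as new vertices of degree two. The total degree is then at most $3k_R$.

A set $I$ of consecutive vertices on the arc, of total degree $\omega(I)$, is surrounded by a thin circle meeting the graph $\omega(I)$ times. Write $I=I^-\cup\{p\}\cup I^+$, in this order, with $\omega(I^\pm)\le\omega(I)/2$. Draw the circles around $I$ and $I^-\cup\{p\}$, and continue with $I^-$ and $I^+$, starting from the set of all vertices. At depth $j$ the sets are disjoint and have $\omega\le3k_R2^{-j}$. So the squares of the new intersection numbers add up to $O(k_R^2)$.

Now every surface has at most three boundary circles. Delete the circles which bound a disk without crossings. Of any parallel circles keep only one, retaining the small circles around the crossings. Finally, push the circles across inessential arcs, which lowers the intersection numbers. The small circles are not affected, since $D$ has no loops.
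\end{proof}

\section{The crossing cocycle}\label{sec:cocycle}

In this section $D$ is a reduced alternating diagram of a prime link $L$, and $M\subset\sth$ is the exterior of $L$. Chains are singular chains of the pair $(M,\partial M)$, so that simplices contained in $\partial M$ are not counted.

\begin{prop}\label{cocycle}
Let $V$ be the vertex set of the disjoint union of any family of pieces $D_i$ with $n_i\ge25$. There is an additive map $\Phi$ from $3$-chains to subsets of $V$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|\Phi(z)|\lesssim|z|$ and $\cut(\Phi(z))\lesssim|\partial z|$ for every $z$;
\item $\Phi$ vanishes on boundaries;
\item $\Phi(z)=V$ if $z$ is a fundamental cycle of $(M,\partial M)$.
\end{enumerate}
\end{prop}

\subsection{The square complex of an alternating link}
We recall the decomposition of Thurston and Menasco \cite{Men}, see also \cite{Lac}. The space $\sth\setminus L$ is the union of two ideal polyhedra, the upper and the lower one. Each has a copy of $D$ as its graph, with the crossings as ideal vertices. Faces are glued to faces of the same color, and every edge of the decomposition has valence four.

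The dual $2$-complex $Y$ has two vertices, an edge for each region and a square for each crossing. The link of each vertex is $\Gamma$. The tori of $\partial M$ are tiled by squares, dually to the cross-sections of the ideal vertices, and $M$ is the mapping cylinder of a cellular map $\partial M\to Y$. This map sends the link of each vertex of the tiling isomorphically onto the corresponding cycle $\Gamma_c$.

Since $\Gamma$ is simple and bipartite, the universal cover $X\subset\widetilde M$ of $Y$ is a CAT(0) square complex. This observation goes back to Weinbaum \cite{Wei}; see \cite[Chapter II.5]{BH}. For the same reason each $\Gamma_c$ is an induced subgraph, so $\partial M\to Y$ is a local isometry. Hence every component of $\partial\widetilde M$ is a plane which maps isomorphically onto a convex subcomplex of $X$. We call it a \emph{flat}. The flats through a vertex correspond to the crossings of $D$.

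We use the standard properties of the hyperplanes, or \emph{walls}, of $X$ \cite{HW}. A wall separates $X$ into two convex sides, and the vertices adjacent to it on one side span a convex subcomplex. It meets a convex subcomplex in at most one wall of that subcomplex. Distinct edges at a vertex $m$ are dual to distinct walls, and these walls cross exactly when the edges span a square. Here the edges at $m$ are named by the regions of $D$. Every wall is black or white, and walls of the same color are disjoint.

Let $\mathcal U$ be the set of all vertices and flats of $X$. Fix any vertex $o$ of $B$. For each vertex $m$ of $X$ we define a map $\pi_m$ from $\mathcal U$ to the vertices of $B$:
\begin{itemize}
\item[-] $\pi_m(m)=o$.
\item[-] If $U$ is the flat through $m$ with link $\Gamma_c$, then $\pi_m(U)=c$.
\item[-] If $m\notin U$, some wall adjacent to $m$ separates $m$ from $U$. Two such walls cross, so there is at most one of each color. We let $\pi_m(U)$ be the region of the black one if it exists, and of the white one otherwise.
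\end{itemize}

\subsection{Tame triples}
For a vertex $h$ of $B$ or $B_i$, let $\St(h)$ consist of $h$ and its neighbors. A triple of vertices is \emph{tame} if two of them coincide or if all three lie in some $\St(h)$. Otherwise it is \emph{wild}. The maps $p_i$ preserve tameness.

We shall see that three elements of $\mathcal U$ look tame from almost everywhere. Projections to the vertices of a tree are a familiar way to obtain bounded cochains \cite{BBFIPP}; we need a version for subtrees.

\begin{lem}\label{subtrees}
Let $A_1,A_2,A_3$ be non-empty subtrees of a tree. For a vertex $v\notin A_j$, let $e_j$ be the first edge from $v$ towards $A_j$. With at most $11$ exceptions, every vertex $v$ satisfies one of the following:
\begin{enumerate}[label=(\roman*)]
\item two of the edges $e_j$ are defined and equal;
\item there is an edge $e$ at $v$ such that, for each $j$, either $e\subset A_j$ or $e=e_j$;
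\item $v$ lies in exactly one of the subtrees, and this subtree contains the two edges $e_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $a_j\in A_j$ and let $v$ be an exception. If $v$ lies in no subtree, it is the median of $a_1,a_2,a_3$. If it lies only in $A_1$, it is the vertex of $A_1$ nearest to $a_2$ or the one nearest to $a_3$. If it lies only in $A_1$ and $A_2$, it is the vertex of $A_1\cap A_2$ nearest to $a_3$. If it lies in all three, it is their only common vertex. This leaves at most $1+6+3+1$ vertices.
\end{proof}

\begin{lem}\label{wild}
For any $U_1,U_2,U_3\in\mathcal U$, there are at most $11^3$ pairs $(m,i)$ for which the triple $(p_i\pi_m(U_j))_{j}$ is wild.
\end{lem}

\begin{proof}
We first show that $(\pi_m(U_j))_j$ is wild for at most $11^2$ vertices $m$. Let $T$ be the tree dual to the black walls. A vertex $v$ of $T$ corresponds to a convex subcomplex $Z_v$ of $X$, which is a tree of white edges. For a black wall $h$ at $v$, let $N(h)$ be the subtree of $Z_v$ adjacent to $h$.

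Each $U\in\mathcal U$ projects onto a subtree $\overline U$ of $T$. Fix $v$. If $v\in\overline U$, put $A(U)=U\cap Z_v$. Otherwise put $A(U)=N(h)$, where $h$ is the first black wall from $v$ towards $\overline U$. For $m\in Z_v$ we have three facts.
\begin{enumerate}
\item If $m\in A(U)$, every white edge at $m$ contained in $A(U)$ is a neighbor of $\pi_m(U)$ in $B$.
\item If $m\notin A(U)$, then $\pi_m(U)$ is the white edge at $m$ pointing towards $A(U)$.
\item If a flat $U$ crosses a black wall $h$ at $v$, then $A(U)\subset N(h)$, and $U$ contains the edge dual to $h$ at each vertex of $A(U)$.
\end{enumerate}
Fact (1) follows from the definitions. Fact (3) holds because $A(U)$ is the white line of $U$ next to $h$. For (2), no black wall adjacent to $m$ separates $m$ from $U$, so a white wall $h'$ does. It meets $Z_v$ in a single edge, which is not in $A(U)$. If $v\in\overline U$ we are done. Otherwise $h'$ does not cross $h$, and $U$ lies beyond both walls. As $h'$ meets $Z_v$, the wall $h$, and hence $N(h)$, must lie beyond $h'$.

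Apply Lemma \ref{subtrees} to the $\overline U_j$. We claim that the triple is tame for all $m\in Z_v$ when $v$ is not an exception.

In case (i), two of the $\pi_m(U_j)$ coincide.

In case (ii), all the $A(U_j)$ lie in one $N(h)$. If $m\notin N(h)$, the three values coincide by (2). If $m\in N(h)$, let $F$ be the edge at $m$ dual to $h$. Each value is $F$, or a crossing adjacent to $F$, or a white edge contained in $N(h)$. So all three lie in $\St(F)$.

In case (iii) we may assume that $U_1$ is a flat crossing the walls which define $A(U_2)$ and $A(U_3)$. Then $A(U_1)\subset A(U_2)\cap A(U_3)$. All three values lie in $\St(\pi_m(U_1))$, by (3) if $m\in A(U_1)$, and by (1) and (2) otherwise. This proves the claim.

For each exceptional $v$, apply Lemma \ref{subtrees} to the subtrees $A(U_j)$ of $Z_v$. By (1) and (2), each of (i), (ii) and (iii) makes the triple tame. This gives the bound $11^2$.

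It remains to show that a triple of vertices of $B$ has a wild image in at most $11$ pieces. To a region $x$ we associate the subtree of the splitting tree formed by the pieces containing it. To a crossing $x$ we associate the single piece of which it is a face. If $i$ is outside the subtree of $x$, then $p_i(x)=c_e$, where $e$ is the first edge towards it. If an edge $e$ at $i$ lies in the subtree, then $p_i(x)=x$ is a neighbor of $c_e$. So a third application of Lemma \ref{subtrees} ends the proof.
\end{proof}

\subsection{Proof of Proposition \ref{cocycle}}
Fix a piece of the family. For vertices $x,y$ of $B_i$ at distance $1$ or $2$, let $P(x,y)=P(y,x)$ be a shortest path between them, seen as a $1$-chain. For all other pairs put $P(x,y)=0$. For a tuple $t$, we write $\partial t$ for the sum of the tuples obtained by omitting one entry.

If $t$ is a tame triple, then $P(\partial t)$ bounds a chain of at most $24$ triangles. Indeed, it is zero if two entries coincide. If $t$ lies in $\St(h)$, compare each of the three paths with the path through $h$, using Lemma \ref{fill}. This chain is unique, because the only non-zero $2$-cycle of $B_i$ has $4n_i\ge100$ triangles. Call it $A_i(t)$, and put $A_i(t)=0$ for wild $t$. For a triple $t$ and a quadruple $q$, define
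\[
\psi_i(t)=P(\partial t)+\partial A_i(t),\qquad \varphi_i(q)=A_i(\partial q).
\]
These functions are symmetric, and they vanish on tuples with a repeated entry. Moreover $\varphi_i\circ\partial=0$ and $\partial\varphi_i(q)=\psi_i(\partial q)$. We have $|\psi_i(t)|\le6$, with $\psi_i(t)=0$ for tame $t$, and $|\varphi_i(q)|\le96$. If the four triples of $q$ are tame, then $\varphi_i(q)$ is a cycle with fewer than $100$ triangles, so it is zero.

Choose a $\pi_1(M)$-equivariant labeling $\widetilde M\to\mathcal U$ which sends each boundary point to its flat, each vertex of $X$ to itself, and each other point to some vertex of $X$. For a singular simplex $\sigma$ of $M$, let $\ell(\sigma)$ be the tuple of labels of the vertices of a lift. For a tetrahedron $\sigma$ and a triangle $\tau$, put
\[
\Phi_i(\sigma)=\sum_m\varphi_i\big(p_i\pi_m\ell(\sigma)\big),\qquad
\Psi_i(\tau)=\sum_m\psi_i\big(p_i\pi_m\ell(\tau)\big),
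\]
where $m$ runs over the vertices of $X$ dual to lifts of the upper polyhedron. By Lemma \ref{wild} these sums are finite, and
\begin{equation}\label{eq:bounded}
\sum_i|\Phi_i(\sigma)|\lesssim1,\qquad\sum_i|\Psi_i(\tau)|\lesssim1 .
\end{equation}
They do not depend on the lift, and they vanish on simplices of $\partial M$. Also $\Phi_i\circ\partial=0$ and $\partial\Phi_i(z)=\Psi_i(\partial z)$.

We now evaluate $\Phi_i$ on the fundamental class. Cut each square of $Y$ along a diagonal. Then $M$ is a union of prisms over the triangles of $\partial M$, and each prism splits into three tetrahedra. Two of them have a repeated label. The third has labels $(U,u_0,u_1,u_2)$, where $u_0u_1u_2$ is a triangle of the flat $U$. By equivariance we may fix $m$ and sum over all such quadruples.

If $m\notin U$, the wall defining $\pi_m(U)$ separates $m$ from every vertex of $U$. So all four values of $\pi_m$ lie in $\St(\pi_m(U))$, and the term is zero. If $U$ is the flat through $m$ with link $\Gamma_c$ and no $u_j$ equals $m$, all four values lie in $\St(c)$, and the term is again zero. The triangles of this flat at $m$ give the quadruples $(c,o,x,y)$, once for each edge $xy$ of $\Gamma_c$, together with quadruples having a repeated entry. Writing $A=A_i\circ p_i$, the total is
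\[
\sum_c\ \sum_{xy\subset\Gamma_c}\big(A(c,x,y)+A(o,x,y)+A(c,o,x)+A(c,o,y)\big).
\]
Every term involving the entry $o$ occurs twice. The remaining terms add up to the image under $p_i$ of the sum of all triangles of $B$. This is the sum of all triangles of $B_i$.

Finally, choose for each vertex $c$ of $D_i$ a triangle of $B_i$ at $c$, and put $c\in\Phi(z)$ when this triangle occurs in $\Phi_i(z)$. Then (b) and (c) hold. If an edge $cc'$ of $D_i$ leaves $\Phi(z)$, then $\partial\Phi_i(z)$ contains a side of a triangle at $c$ or at $c'$. Hence $\cut(\Phi(z))\le8\sum_i|\Psi_i(\partial z)|$, and (a) follows from \eqref{eq:bounded}.\qed

\section{The proof of the main theorem.}\label{sec:proof}

\subsection{From carvings to curves}

\begin{prop}\label{upper}
If $D$ is a connected reduced diagram of $L$, then $\En(L)\lesssim\qw(D)$.
\end{prop}

\begin{proof}
Take the circles of Lemma \ref{pants} and double one of them. From the annulus between the two copies remove a small disk missing $D$. We obtain a rooted binary tree of pairs of pants, with the crossings as leaves. Let $k_v\ge1$ be the number of points of $D$ on the boundary of the surface $v$. Then $\sum k_v^2\lesssim\qw(D)$.

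\emph{The drawing.} A node $v$ of depth $j$ receives a round disk of radius $r_v=8^{-j}$, divided into a concentric \emph{core} of radius $3r_v/4$ and a \emph{collar}. The disks of its children are centered at distance $3r_v/8$ from its center, on opposite sides. Let $R_v$ be the disk of $v$ minus the disks of its children. In the core of a leaf we draw two perpendicular diameters.

Disjoint essential arcs in a pair of pants form at most three parallel families, and there are finitely many configurations of families up to homeomorphism. For each configuration we fix, once and for all, disjoint smooth bands in the core minus the two disks, with fibers which are radial near the boundary circles. The arcs of a family are drawn as equally spaced fibers of its band.

On each side of a collar we now have $k$ endpoints, with angular gaps $\gtrsim1/k$. They must be joined by a given bijection preserving the cyclic order. Lift the angles to increasing sequences $\theta_l$ and $\theta'_l$ with $|\theta_l-\theta_l'|\le3\pi$. Join them by the curves of angle $(1-\chi)\theta_l+\chi\theta'_l$, where $\chi$ is a fixed smooth step function of the rescaled radius. The gaps remain $\gtrsim1/k$. The resulting drawing is the image of $D$ under an orientation-preserving homeomorphism of $\stw$.

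The arcs in the core and in the collar of $v$ have length $\asymp r_v$ and curvature $\lesssim1/r_v$. Cut each of them into a fixed odd number of \emph{segments} of equal length, each turning by at most $1/10$. Let $u,v$ be equal or adjacent nodes, and put $r=r_u$ and $k=k_u+k_v$. By construction, in $R_u\cup R_v$:
\begin{enumerate}
\item disjoint segments are at distance $\gtrsim r/k$;
\item a disk of radius $\rho\gtrsim r/k$ contains length $\lesssim k\rho^2/r$ of the drawing.
\end{enumerate}

\emph{The heights.} Give independent random heights to the endpoints of the segments. An endpoint in $R_v$ receives a height uniform in $[r_v,2r_v]$, except that the two ends of an undercrossing segment receive heights uniform in $[-2r_v,-r_v]$. On a common boundary we use either node. Interpolate along each segment by a fixed smooth step function. This gives a smooth representative $\gamma$ of $L$, and we bound its expected energy.

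Two consecutive segments at $v$ lift to a curve of length $\asymp r_v$ and curvature $\lesssim1/r_v$, whose chords are comparable to its arcs. On it the integrand is $\lesssim r_v^{-2}$. The same bound holds for the two segments of a crossing. These pairs of segments, together with the pairs of equal segments, contribute $\lesssim\sum k_v$.

Let $x,y$ lie over disjoint segments of $R_u\cup R_v$, with $u,v$ equal or adjacent, and let $\rho$ be their horizontal distance. Their heights are independent and have densities $\lesssim1/r$. So the expectation of $|x-y|^{-2}$ is
\[
\lesssim\frac1r\int_{\mathbb R}\frac{dh}{\rho^2+h^2}=\frac{\pi}{r\rho}.
\]
By (1) and (2), summing over dyadic values of $\rho$, the integral of this in $y$ is $\lesssim k/r$. The total length is $\lesssim kr$, so these pairs contribute $\lesssim(k_u+k_v)^2$.

Lastly, let $u,v$ be at distance $j\ge2$ in the tree, with last common ancestor $a$. Then $R_u$ and $R_v$ are at distance $\gtrsim r_a$, and they contribute
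\[
\lesssim k_uk_v\,r_ur_v/r_a^2\le(k_u^2+k_v^2)\,8^{-j}.
\]
There are at most $3\cdot2^{j}$ nodes at distance $j$ from a given one. Hence the expected energy is $\lesssim\sum k_v^2$.
\end{proof}

\subsection{From curves to boxes}
Let $\gamma$ be a smooth link with unit tangent $T$. For $x\ne y$ on $\gamma$, let $\alpha,\beta\in[0,\pi]$ be the angles which the chord $xy$ makes with $T(x)$ and $T(y)$. The \emph{symmetric energy} \cite{BS} is
\[
\En_s(\gamma)=\iint\frac{\sin\alpha\,\sin\beta}{|x-y|^2}\,dx\,dy .
\]
We call a pair \emph{remote} if $d(x,y)\ge2|x-y|$. Clearly
\begin{equation}\label{eq:remote}
\iint_{\text{remote}}\frac{dx\,dy}{|x-y|^2}\le\frac43\,\En(\gamma).
\end{equation}
The computation in the next lemma is close to that of Blatt \cite{Bla}.

\begin{lem}\label{sym}
If $\gamma$ represents $L$, then $\crs(L)\lesssim\En_s(\gamma)\lesssim\En(\gamma)$.
\end{lem}

\begin{proof}
The average number of crossings of a projection is
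\[
\frac1{4\pi}\iint\frac{|\det(T(x),T(y),x-y)|}{|x-y|^3}\,dx\,dy
\]
\cite{FHW}, which gives the first inequality. For the second, by \eqref{eq:remote} and symmetry, it suffices to bound $\iint\sin^2\alpha/d^2$ on each component.

Use arclength, and let $y=x+w$ with $w=d(x,y)$; the case $y=x-w$ is the same. Let $\mu$ be the mean of $T$ on $[x,x+w]$, and put $g(h)=\int|T(x+h)-T(x)|^2dx$. Then $\sin\alpha\le|T(x)-\mu|$ and $g(h)\le4g(h/2)$. Also $1-|\mu|^2$ is half the mean of $|T(s)-T(t)|^2$ over $s,t\in[x,x+w]$. Hence, for fixed $w$,
\[
\int\sin^2\alpha\,dx\le\frac1w\int_0^wg\le\frac8w\int_0^{w/2}g\le\frac{16}{w^2}\int_0^w(w-h)g(h)\,dh=16\int(1-|\mu|^2)\,dx .
\]
The integrand of $\En$ equals $(1-|\mu|^2)/|x-y|^2$, which is at least $(1-|\mu|^2)/w^2$. Dividing by $w^2$ and integrating in $w$ ends the proof.
\end{proof}

A \emph{box system} is obtained from a cube containing $\gamma$ in its interior by bisecting indefinitely, in its three directions in turn. We require $\gamma$ to be transverse to the faces and to miss the edges of all boxes. For a box $Q$, put $k_Q=|\gamma\cap\partial Q|$, an even number. We call $Q$ \emph{thin} if $k_Q\le2$, and \emph{thick} otherwise.

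\begin{lem}\label{boxes}
There is a box system with $\sum_{Q\ \mathrm{thick}}k_Q^2\lesssim\En(\gamma)$.
\end{lem}

\begin{proof}
Rescale $\gamma$ into the open ball of radius $1/2$ about the origin. Translate $[-1,1]^3$ by a uniform vector of $[-1/2,1/2]^3$, and apply a uniform rotation. Almost surely this gives a box system. Put $s_j=2^{-j}$. The boxes created at steps $3j+1,3j+2,3j+3$ form \emph{generation} $j$. Their sides are $s_j$ or $2s_j$, and their faces lie in three uniformly distributed families of parallel planes with spacing $s_j$. A \emph{$j$-pair} is an ordered pair of distinct points of $\gamma$ on one of these planes, at distance at most $100s_j$. Let $N_j$ be the number of $j$-pairs.

Parametrize the planes $\{\xi:u\cdot\xi=t\}$ through $x,y\in\gamma$ by the angle $\theta$ of the unit normal $u\perp x-y$. Differentiating $u\cdot(x-y)=0$ and $t=u\cdot x$ shows that the map $(x,y,\theta)\mapsto(u,t)$ has Jacobian
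\[
\frac{|u\cdot T(x)|\,|u\cdot T(y)|}{|x-y|}\le\frac{\sin\alpha\,\sin\beta}{|x-y|}.
\]
By the area formula, the expectation of $\sum_jN_j$ is
\[
\lesssim\iint\frac{\sin\alpha\,\sin\beta}{|x-y|}\sum_{j:\ 100s_j\ge|x-y|}\frac1{s_j}\,dx\,dy\lesssim\En_s(\gamma).
\]
By Lemma \ref{sym} we can fix a system with $\sum N_j\lesssim\En(\gamma)$.

If the faces of $Q$ meet $\gamma$ in $k_1,\dots,k_6$ points, then $k_Q^2\le36+12\sum_l k_l(k_l-1)$. Over all boxes, the last terms add up to $O(\sum N_j)$. It remains to count the thick boxes. Those of generation $j$ whose boundary contains a point of a $j$-pair number $O(N_j)$.

Let $Q$ be any other thick box of generation $j$. After leaving $Q$, the curve travels more than $100s_j$ before it returns to the plane of the face it crossed, and hence before it returns to $Q$. Orient $\gamma$ and take two distinct points where it leaves $Q$. Their distance along $\gamma$ exceeds $100s_j$. Let $I$ and $J$ be the arcs of length $s_j$ starting at them. All pairs of $I\times J$ are remote and have $|x-y|\le6s_j$, and $\iint_{I\times J}s_j^{-2}=1$. A given pair arises from $O(1)$ boxes in each generation, and $\sum_{6s_j\ge|x-y|}s_j^{-2}\lesssim|x-y|^{-2}$. By \eqref{eq:remote}, the number of these boxes is $\lesssim\En(\gamma)$.
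\end{proof}

\subsection{Proof of Theorem \ref{main}}
The upper bound is Proposition \ref{upper}. Let now $L$ be prime, let $D$ be alternating, and let $\gamma$ represent $L$. Let $n_0\ge25$ be a universal constant, to be chosen below. We apply Proposition \ref{cocycle} to the pieces with $n_i\ge n_0$. The other pieces contribute $O(n)$ to \eqref{eq:glue}, and $n=\crs(L)\lesssim\En(\gamma)$ by Lemma \ref{sym}. So it is enough to prove
\begin{equation}\label{eq:goal}
\sum_{n_i\ge n_0}\qw(D_i)\lesssim\En(\gamma).
\end{equation}

Take the box system of Lemma \ref{boxes}. It has finitely many thick boxes. We stop it at a depth where every box misses $\gamma$ or meets it in one nearly straight, hence unknotted, arc. Let $M$ be the complement in $\sth$ of an open tube around $\gamma$, so thin that it meets the faces in small convex disks around the points of $\gamma$.

\emph{The chain of a box.} In each of the three families of parallel planes, choose one of the two edge directions. On each face of a box $Q$, draw the full segment in the chosen direction through every point of $\gamma$. These segments and the edges of $Q$ cut the surface $\partial Q\cap M$ into disks. A triangulation of this surface is \emph{adapted} if it subdivides this decomposition. There is an adapted triangulation with $O(1+k_Q)$ triangles.

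Given a triangulation $\mathcal T$ of $\partial Q\cap M$, let $z$ be a fundamental chain of $Q\cap M$ whose boundary is $\mathcal T$ modulo $\partial M$. It is unique up to relative boundaries, because $H_3(Q\cap M,Q\cap\partial M)=0$. So the set $S(Q,\mathcal T)=\Phi(z)\subset V$ is well defined, and
\begin{equation}\label{eq:cutbox}
\cut(S(Q,\mathcal T))\lesssim|\mathcal T|.
\end{equation}
We need three claims. Their constants do not depend on $n_0$.

\smallskip
\noindent\emph{Claim 1. If $\mathcal T,\mathcal T'$ are adapted, then $|S(Q,\mathcal T)+S(Q,\mathcal T')|\lesssim|\mathcal T|+|\mathcal T'|$.}

On each edge of the decomposition the two subdivisions add up to a $1$-cycle, which we cone off inside that edge. On each disk, the two triangulations and the cones on its edges add up to a $2$-cycle, which we cone off inside that disk. The result is a $3$-chain of size $O(|\mathcal T|+|\mathcal T'|)$ with boundary $\mathcal T+\mathcal T'$ modulo $\partial M$. Adding it to $z$ and applying Proposition \ref{cocycle}(a) proves the claim.

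\smallskip
Fix for each box an adapted $\mathcal T_Q$ with $O(1+k_Q)$ triangles, and put $S^0_Q=S(Q,\mathcal T_Q)$.

\smallskip
\noindent\emph{Claim 2. If $Q',Q''$ are the halves of $Q$, then $|S^0_Q+S^0_{Q'}+S^0_{Q''}|\lesssim1+k_{Q'}+k_{Q''}$.}

On any face of $Q'$ or $Q''$, the segments drawn for the three boxes are parallel. So $(\partial Q'\cup\partial Q'')\cap M$ has a triangulation with $O(1+k_{Q'}+k_{Q''})$ triangles which is adapted to all three. For this triangulation the three sets add up to zero, and Claim 1 applies.

\smallskip
\noindent\emph{Claim 3. If $Q$ is thin, then $S_Q^0$ differs in $O(1)$ elements from a set $S_Q\in\{\emptyset,V\}$. We may take $S_Q=V$ for the initial cube and $S_Q=\emptyset$ for the final boxes.}

Since $L$ is prime, one of the two sides of $\partial Q$ in $\sth$ misses $\gamma$ or meets it in an unknotted arc. Its intersection with $M$ is a ball, or a product $(\partial Q\cap M)\times[0,1]$ with the rest of its boundary in $\partial M$. Thus $\mathcal T_Q$ extends to a fundamental chain of that side with $O(1)$ simplices. The values of $\Phi$ on the two sides add up to $V$, by Proposition \ref{cocycle}(c). The trivial side is the outside for the initial cube and the inside for the final boxes. This proves the claim.

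\smallskip
Put $S_Q=S_Q^0$ for thick boxes. By \eqref{eq:cutbox}, $\cut(S_Q)\lesssim k_Q$ if $Q$ is thick, while $\cut(S_Q)=0$ if $Q$ is thin. For a box with halves $Q',Q''$, let $R_Q=S_Q+S_{Q'}+S_{Q''}$. By Claims 2 and 3,
\[
|R_Q|\le C(1+k_{Q'}+k_{Q''})
\]
for a universal constant $C$. We choose $n_0>5C$. If the three boxes are thin, then $R_Q\in\{\emptyset,V\}$ and $|R_Q|<n_0$, so $R_Q=\emptyset$. Otherwise $|R_Q|$ is bounded by a multiple of $k$ for one of the thick boxes among the three. Therefore
\begin{equation}\label{eq:total}
\sum_Q\big(\cut(S_Q)^2+|R_Q|^2\big)\lesssim\sum_{Q\ \mathrm{thick}}k_Q^2\lesssim\En(\gamma).
\end{equation}

Since $S_Q\subset S_{Q'}\cup S_{Q''}\cup R_Q$, we obtain a cover as follows. The children of $S_Q$ are $S_{Q'}\cup S_{Q''}$ and $R_Q$. The first has children $S_{Q'}$ and $S_{Q''}$. The second is halved repeatedly down to single vertices; as $\cut(S)\le4|S|$, the squares of the cuts so created add up to $O(|R_Q|^2)$. By \eqref{eq:total}, the squares of all the cuts of this cover add up to $O(\En(\gamma))$.

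The cover restricts to a cover of each piece $D_i$. Since $\sum_i\cut(S\cap D_i)^2\le\cut(S)^2$ for every $S\subset V$, Lemma \ref{uncross} gives \eqref{eq:goal}.\qed

\section{Crossing number and tree-width}\label{sec:cons}

\subsection{Proof of Theorem \ref{nlogn}}
A minimal diagram $D$ of a non-split link is connected and reduced. For the upper bound it thus suffices to show $\qw(D)\lesssim n\log n$. We use the theorem of Lipton and Tarjan \cite{LT}: from a planar graph with $s$ weighted vertices one can remove $O(\sqrt s)$ vertices so as to leave two non-adjacent sets, each with at most $2/3$ of the total weight. We add the removed vertices to one of the two sets.

Let $S$ be a set of $s$ crossings with $\cut(S)=b$, where $s$ exceeds a large constant. Split it using unit weights. Then split each part, weighting a crossing by its number of edges to the complement of $S$. The four resulting sets have at most $3s/4$ elements. Their cuts $b_j$ satisfy $b_j\le2b/3+O(\sqrt s)$ and $\sum b_j\le b+O(\sqrt s)$, so that
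\[
\sum_j b_j^2\le\tfrac34b^2+O(s).
\]
Start from the set of all crossings and repeat. By induction, the squares of the cuts in each round add up to $O(n)$. After $O(\log n)$ rounds all the sets have bounded size, and splitting them further costs $O(n)$.

For the lower bound, let $D$ be the medial graph of the rectangular grid graph with $a\times(a+1)$ vertices, with alternating crossings. It has $n=2a^2-1$ crossings. Its strands follow the diagonal billiard paths in an $a\times(a+1)$ rectangle, so it has $\gcd(a,a+1)=1$ component. The grid graph is $2$-connected, so $D$ is reduced and prime, and by Menasco's theorem it represents a prime knot $K$, see \cite{Lic}.

The crossings coming from horizontal edges form a rectangular array with comparable sides. Neighbors in this array are at distance at most two in $D$, and every other crossing is adjacent to the array. The isoperimetric inequality for the square grid therefore gives
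\[
\cut(S)^2\gtrsim\min(|S|,n-|S|).
\]
In any carving, choose a node each of whose branches has at most $n/2$ leaves. The sum of $\min(|S|,n-|S|)$ over the edges of the carving equals the sum of the distances from this node to the leaves. As the degrees are at most three, this sum is $\gtrsim n\log n$. Hence $\qw(D)\gtrsim n\log n$, and Theorem \ref{main} applies.\qed

\subsection{Proof of Theorem \ref{treewidth}}
In both cases $(M,\partial M)$ has a fundamental cycle $\sum_x z_x$, indexed by the vertices of $G$, with $|z_x|\lesssim1$ and $|\partial\sum_{x\in S}z_x|\lesssim\cut(S)$ for every $S$. For a triangulation, let $z_x$ be the barycentric subdivision of the tetrahedron $x$. For a diagram, which is connected, regard $\sth$ as the suspension of $\stw$ and cut $M$ along the suspension of the dual graph. This gives one standard block for each crossing, and the blocks are glued along one annulus for each edge.

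Apply Proposition \ref{cocycle} to the pieces with $n_i\ge25$. Root a carving of $G$ realizing $\cw(G)$, and replace each of its sets $S$ by $\Phi(\sum_{x\in S}z_x)$. The root carries $V$, each set is the sum of its children, and all cuts are $\lesssim\cw(G)$. The leaves carry sets of bounded size, which we split into single vertices. This gives a cover of each of these pieces, so $\cw(D_i)\lesssim\cw(G)+1$ by Lemma \ref{uncross}. The same bound is trivial for the other pieces. By \eqref{eq:glue}, $\cw(D)\lesssim\cw(G)+1$, and the theorem follows.\qed

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, arXiv:math/9906182.

\bibitem{Bie} D. Bienstock, \emph{On embedding graphs in trees}, J. Combin. Theory Ser. B \textbf{49} (1990).

\bibitem{Bla} S. Blatt, \emph{Boundedness and regularizing effects of O'Hara's knot energies}, J. Knot Theory Ramifications \textbf{21} (2012).

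\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini and M. B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. \textbf{6} (2014).

\bibitem{BS} G. Buck and J. Simon, \emph{Thickness and crossing number of knots}, Topology Appl. \textbf{91} (1999).

\bibitem{CKP} A. Champanerkar, I. Kofman and J. Purcell, \emph{Right-angled polyhedra and alternating links}, Algebr. Geom. Topol. \textbf{22} (2022).

\bibitem{DEPZ} Y. Diao, C. Ernst, A. Por and U. Ziegler, \emph{The ropelengths of knots are almost linear in terms of their crossing numbers}, arXiv:0912.3282.

\bibitem{FHW} M. Freedman, Z.-X. He and Z. Wang, \emph{M\"obius energy of knots and unknots}, Ann. of Math. \textbf{139} (1994).

\bibitem{GG} M. Gromov and L. Guth, \emph{Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math. J. \textbf{161} (2012).

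\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{HSW} K. Husz\'ar, J. Spreer and U. Wagner, \emph{On the treewidth of triangulated 3-manifolds}, J. Comput. Geom. \textbf{10} (2019).

\bibitem{KS} R. Kusner and J. Sullivan, \emph{M\"obius-invariant knot energies}, in: Ideal Knots, World Scientific, 1998.

\bibitem{Lac} M. Lackenby, \emph{The volume of hyperbolic alternating link complements}, Proc. London Math. Soc. \textbf{88} (2004).

\bibitem{Lic} W. B. R. Lickorish, \emph{An introduction to knot theory}, Springer, 1997.

\bibitem{LT} R. Lipton and R. Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. \textbf{36} (1979).

\bibitem{LdM} C. Lunel and A. de Mesmay, \emph{A structural approach to tree decompositions of knots and spatial graphs}, Proc. 39th Symposium on Computational Geometry, 2023.

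\bibitem{Men} W. Menasco, \emph{Polyhedra representation of link complements}, Contemp. Math. \textbf{20} (1983).

\bibitem{dMPSS} A. de Mesmay, J. Purcell, S. Schleimer and E. Sedgwick, \emph{On the tree-width of knot diagrams}, J. Comput. Geom. \textbf{10} (2019).

\bibitem{OH} J. O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991).

\bibitem{Par} J. Pardon, \emph{On the distortion of knots on embedded surfaces}, Ann. of Math. \textbf{174} (2011).

\bibitem{RR} J. L. Ram\'irez Alfons\'in and I. Rasskin, \emph{Ball packings for links}, arXiv:2010.00580.

\bibitem{RS} E. Rawdon and J. Simon, \emph{M\"obius energy of thick knots}, Topology Appl. \textbf{125} (2002).

\bibitem{GMX} N. Robertson and P. Seymour, \emph{Graph minors X. Obstructions to tree-decomposition}, J. Combin. Theory Ser. B \textbf{52} (1991).

\bibitem{ST} P. Seymour and R. Thomas, \emph{Call routing and the ratcatcher}, Combinatorica \textbf{14} (1994).

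\bibitem{Wei} C. Weinbaum, \emph{The word and conjugacy problems for the knot group of any tame, prime, alternating knot}, Proc. Amer. Math. Soc. \textbf{30} (1971).

\end{thebibliography}

\end{document}
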